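# Complete ionization of the relativistic hydrogen atom by a plane wave of arbitrary intensity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirac equation for a hydrogen atom in a periodic electromagnetic plane wave, with a point Coulomb nucleus and without the dipole approximation. The wave has finitely many harmonics and arbitrary intensity, and its highest harmonic is not circularly polarized.

We prove that the Floquet operator has no singular continuous spectrum and no eigenvalues away from its thresholds. For each choice of amplitudes, threshold eigenvalues can occur for at most countably many frequencies. At every other frequency there are no Floquet bound states and every initial state is completely ionized.

**Keywords:** Ionization, Dirac equation, Coulomb potential, Floquet theory, Volkov solutions, Carleman estimates.

## 1. Introduction

We consider the Dirac equation for $\psi(x,t)\in\mathbb C^4$, $x\in\mathbb R^3$,

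$$
i\,\partial_t\psi=H(t)\psi,\qquad H(t)=\alpha\cdot\big(p-A(t+x_3)\big)+\beta m+V,\qquad V=-\frac{\gamma}{|x|}.\tag{1.1}
$$

Here $\hbar=c=1$, $p=-i\nabla$, $m>0$, and $\alpha_1,\alpha_2,\alpha_3,\beta$ are the Dirac matrices. The potential $A$ describes a transverse plane wave,

$$
A(\varphi)=\sum_{0<|j|\le d}A_je^{-ij\omega\varphi},\qquad A_{-j}=\overline{A_j}\in\mathbb C^2\times\{0\},\qquad\omega>0.\tag{1.2}
$$

No bound is imposed on the amplitudes $A_j$. We assume throughout that

$$
0<\gamma\le\tfrac1{40},\qquad A_d\cdot A_d\neq0.\tag{1.3}
$$

Dot products and squares of complex vectors are bilinear. The first condition covers hydrogen ($\gamma\approx1/137$), He$^+$ and Li$^{2+}$. For the monochromatic wave $A=(a_1\cos\omega\varphi,\,a_2\sin\omega\varphi,\,0)$ the second says that $a_1^2\ne a_2^2$.

We say that *complete ionization* occurs if, for every $\psi(\cdot,0)\in L^2$ and every ball $B$,

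$$
\int_B|\psi(x,t)|^2dx\to0\qquad\text{as }t\to\pm\infty.\tag{1.4}
$$

### 1.1. Nature of the results

For any $\gamma$, $m$ and $A_j$ as above, **complete ionization occurs at every frequency $\omega$ outside an at most countable set**; see Theorem 6 in §3.4. At all frequencies, a Floquet bound state must have quasi-energy $\pm M$ modulo $\omega$, where

$$
M=\Big(m^2+\sum_j|A_j|^2\Big)^{1/2}
$$

is the mass of an electron dressed by the wave.

Whether a periodic field of arbitrary strength must ionize an atom is the question behind the work of Costin, Costin and Lebowitz [3]. They gave a criterion for compactly supported Schrödinger potentials and verified it for potentials proportional to a characteristic function. The answer is not always positive, even for a point interaction [4]. Ionization was later proved for a one-dimensional $\delta$ potential in a dipole field [5], and for the Coulomb potential with radial, compactly supported harmonic forcing [6]. For hydrogen in a dipole field, resonances and weak fields are treated in [8, 20], and [13] reduces ionization to the absence of point spectrum.

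These results are nonrelativistic, and none treats a propagating wave. At high intensity both the nonrelativistic and the dipole approximation fail, and (1.1) is the standard model; see [2] for recent numerical work. We know of no earlier nonperturbative ionization theorem for it.

We do not prove that the exceptional set of frequencies is empty, and we do not treat circular polarization. The bound $1/40$ comes from the method and has not been optimized.

### 1.2. Strategy of the approach

We use the phase $\varphi=t+x_3$ in place of time. The free (Volkov) solutions [18] then contain the factor $\exp\big(-\frac{i}{2q}\int A^2d\varphi\big)$, where $q$ is the momentum dual to $x_3$. Their $n$-th Fourier coefficients in $\varphi$ have size roughly $(C/|nq|)^{|n|/2d}$.

In §3 we deform momentum space so as to avoid both the open channels and the plane $q=0$. In §4 we deduce that a bound state decays exponentially in $x$, and that its coefficients are $O\big((C/|n|)^{|n|/2d}\big)$, as if small $q$ were absent. Exponential decay means analyticity in $q$, so the two properties conflict. In §5 a Carleman estimate in the variables $(x_3,n)$ turns the conflict into a contradiction. The thresholds are treated in §6 by monotonicity in $\omega$.

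Momentum-space distortion comes from [14, 16], following [1]; see also [10]. The positivity behind it is a Mourre-type estimate [12]. The idea of excluding bound states through their high Fourier modes, or their growth in complex time, is in [3, 5, 6]. The separate treatment of finite and infinite decay rates follows [7], and §5 uses Hörmander's commutator method [9, Ch. 28].

## 2. Light-front form, link with Floquet theory

Let $\mathbb T=\mathbb R/(2\pi/\omega)\mathbb Z$, with normalized measure, and $\mathcal H=L^2(\mathbb R^3\times\mathbb T;\mathbb C^4)$. Inner products are antilinear in the first entry.

Since $\gamma<1/2$, the operator $\alpha\cdot p+\beta m+V$ is self-adjoint on $H^1$, and $\alpha\cdot A$ is bounded. Thus (1.1) has a unitary propagator $\mathcal U(t,s)$, with propagation speed at most one. The quasi-energy operator

$$
K=H(t)-i\partial_t
$$

is self-adjoint in $\mathcal H$. Finite Fourier sums whose coefficients are $C_c^\infty$ in momentum space form a core. We have [19]

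$$
(e^{-isK}g)(t)=\mathcal U(t,t-s)g(t-s).\tag{2.1}
$$

The eigenfunctions of $K$ with eigenvalue $\lambda$ are the functions $e^{i\lambda t}\mathcal U(t,0)\psi_0$ with $\mathcal U(2\pi/\omega,0)\psi_0=e^{-2\pi i\lambda/\omega}\psi_0$. These are the *Floquet bound states*. The *thresholds* are the points of

$$
\mathcal T=\{M,-M\}+\omega\mathbb Z.
$$

Rescaling $x$ and $t$, we assume from now on that $M=1$.

Fix $\lambda\in\mathbb R$. The unitary substitution $g(x,t)=e^{-i\lambda x_3}u(x,t+x_3)$ transforms $K-\lambda$ into

$$
L=\alpha\cdot(p-A(\varphi))+\beta m+V-2NP_+,\qquad N=i\partial_\varphi+\lambda,\qquad P_\pm=\tfrac12(1\pm\alpha_3).\tag{2.2}
$$

We write

$$
u^\pm=P_\pm u,\qquad u=\sum_nu_ne^{-in\omega\varphi},\qquad E_n=\lambda+n\omega,\qquad p=(p_\perp,q).
$$

Thus $N$ multiplies $u_n$ by $E_n$. The matrices $\alpha_1,\alpha_2,\beta$ exchange the ranges of $P_+$ and $P_-$. In momentum space $V$ has kernel $-\gamma k(p,p')$, where $k=(2\pi^2|p-p'|^2)^{-1}$. We write $\hat u$ for the Fourier transform in $x$ when the two representations must be distinguished.

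**Remark 1.** For $p\in\mathbb C^3$, let $L^0(p)$ be the ordinary differential operator on $\mathbb T$ obtained by dropping $V$ from (2.2). Then $L^0(p)-\zeta$ is invertible if

$$
q+\zeta\ne0\quad\text{and}\quad p^2+1-\zeta^2-2E_n(q+\zeta)\neq0\ \text{ for all }n.\tag{2.3}
$$

Indeed, the first condition allows us to eliminate $u^-$. What remains for $u^+$ is the scalar first-order operator $q^2-\zeta^2+(p_\perp-A)^2+m^2-2(q+\zeta)N$. An integrating factor replaces $(p_\perp-A)^2+m^2$ by its mean $p_\perp^2+1$.

## 3. Distorted equation, compactness and analyticity

### 3.1. The spaces

For parameters $\Lambda\ge1$ and $0\le\delta\le1$, put

$$
\langle p\rangle=(p^2+\Lambda^2)^{1/2},\qquad\rho=\frac{\langle p\rangle}{1+\delta\langle p\rangle},
$$

$$
\|u\|_{\pm1}=\|\rho^{\pm1/2}u\|,\qquad\|u\|_*=\|\rho^{1/2}\langle p\rangle^{-1}u\|.
$$

Then $\|u\|_*\le\|u\|_{-1}\le\sqrt2\|u\|\le2\|u\|_1$. Let $\mathcal H_{\pm1}$ be the corresponding spaces, and let

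$$
\mathcal X=\{u\in\mathcal H_1:Lu\in\mathcal H_{-1}\}
$$

with the graph norm. If $\delta>0$, this is the domain of $L$. If $\delta=0$, it consists of the $u\in\mathcal H_1$ with $Nu^+\in\mathcal H_{-1}$. In both cases $\langle u,Lu\rangle$ is real on $\mathcal X$.

### 3.2. The distortion

Let $e$ be one of the six vectors $\pm e_j$. For small $\varepsilon>0$ and small $\theta\in\mathbb C$, define

$$
v=\rho\Big(\frac{2qp}{\langle p\rangle^2}-e_3\Big),\qquad w=v+\varepsilon\rho e,\qquad\Gamma_\theta(p)=p+\theta w(p),\qquad J_\theta=\det\Gamma_\theta'.\tag{3.1}
$$

For real $\theta$, the map $f\mapsto f_\theta=J_\theta^{1/2}f\circ\Gamma_\theta$ is unitary. It transforms $L$ into

$$
L_\theta=L+B_\theta,\qquad B_\theta=\theta\,\alpha\cdot w+V_\theta-V,
$$

where $V_\theta$ has kernel

$$
-\frac{\gamma\,J_\theta(p)^{1/2}J_\theta(p')^{1/2}}{2\pi^2\,(\Gamma_\theta(p)-\Gamma_\theta(p'))^2}.
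$$

The same formulas define $L_\theta$ for complex $\theta$.

**Lemma 2.** *For small $\varepsilon$ and $|\theta|$, the operator $B_\theta:\mathcal H_1\to\mathcal H_{-1}$ is analytic in $\theta$ and has norm at most $C|\theta|$. For $u\in\mathcal H_1$,*

$$
\operatorname{Re}\langle u,(\partial_\theta B_\theta)u\rangle\ge\tfrac15\|u\|_1^2-C\|(Lu)^-\|_*^2-C\Lambda^2\|u^+\|_*^2.\tag{3.2}
$$

*If $u\in\mathcal X$ and $\operatorname{Im}\theta\ne0$, then*

$$
\tfrac16\|u\|_1^2\le\frac{\operatorname{Im}\langle u,L_\theta u\rangle}{\operatorname{Im}\theta}+C\|(L_\theta u)^-\|_*^2+C\Lambda^2\|u^+\|_*^2.\tag{3.3}
$$

*The constants and smallness conditions are independent of $\Lambda$, $\delta$ and $\lambda$. The same estimates hold for a single Fourier mode, with $A$ deleted from $L$.*

The proof is in Appendix A.

### 3.3. Analytic structure of the resolvent

Call $f\in\mathcal H$ *admissible* if $\theta\mapsto f_\theta$ extends analytically to a fixed small disk. By a *Gaussian* we mean a polynomial times $e^{-\mu(p-p_0)^2}$, with $\mu>0$ and $p_0\in\mathbb C^3$. Finite Fourier sums with Gaussian coefficients are admissible.

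If $\delta=1$, then $w$ is bounded. Taylor's formula then shows that $\chi f$ is admissible for every $f\in\mathcal H$ and every bounded, compactly supported $\chi(x)$, and that $f\mapsto(\chi f)_\theta$ is bounded.

**Proposition 3.** *Let $\lambda\notin\mathcal T$, $\Lambda=1$ and $\delta\in\{0,1\}$. Let $\theta=\pm i\kappa$, with $\varepsilon,\kappa>0$ small enough. Then $(L_\theta-\zeta)^{-1}:\mathcal H_{-1}\to\mathcal X$ is meromorphic near $\zeta=0$. For admissible $f,g$ and small $\zeta$ with $\pm\operatorname{Im}\zeta<0$,*

$$
\langle f,(L-\zeta)^{-1}g\rangle=\langle f_{\bar\theta},(L_\theta-\zeta)^{-1}g_\theta\rangle.\tag{3.4}
$$

The proof is in Appendix B.

### 3.4. Time asymptotics and ionization

The main work lies in the next two statements.

**Proposition 4.** *$K$ has no eigenvalues outside $\mathcal T$.*

This is proved in §§4–5.

**Proposition 5.** *For fixed $\gamma,m,A_j$, the set $\mathcal E$ of frequencies for which $K$ has an eigenvalue in $\mathcal T$ is at most countable.*

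This is proved in §6.

**Theorem 6.** *Assume (1.2) and (1.3).*

*(i) For every $\omega>0$, $K$ has no singular continuous spectrum and no eigenvalues outside $\mathcal T$. If $\chi(x)$ is bounded and compactly supported, $\chi(K-z)^{-1}\chi$ continues analytically from either half-plane across $\mathbb R\setminus\mathcal T$.*

*(ii) For every $\omega>0$, (1.4) holds for all initial states orthogonal to the Floquet bound states with quasi-energies $\pm M$.*

*(iii) If $\omega$ is not in the at most countable set $\mathcal E$, then the spectrum of $K$ is purely absolutely continuous and complete ionization occurs.*

*Proof.* (i) Proposition 3 with $\delta=1$ gives a meromorphic continuation near each $\lambda\notin\mathcal T$. By Proposition 4, $\zeta(L-\zeta)^{-1}\to0$ strongly as $\zeta\to0$ along the imaginary axis. Hence there is no pole at $\lambda$.

By Kato's smoothness theory [15, Theorem XIII.30], these resolvent bounds imply

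$$
\int_{\mathbb R}\|\chi e^{-isK}g\|^2ds<\infty\tag{3.5}
$$

whenever $g$ has compact spectral support in $\mathbb R\setminus\mathcal T$. They also imply that the spectrum in $\mathbb R\setminus\mathcal T$ is absolutely continuous. The set $\mathcal T$ is discrete, so (i) follows.

(ii) The integrand in (3.5) is uniformly continuous, so it tends to zero. By density, $\chi e^{-isK}g\to0$ for every $g$ orthogonal to the eigenfunctions of $K$.

Take $g(t)=\psi(\cdot,t)$ for $0\le t<2\pi/\omega$, and $s=2\pi j/\omega$. By (2.1), the integral of $\|\chi\psi(\cdot,t)\|^2$ over the $j$-th period tends to zero. Applying this to a larger ball and using finite propagation speed gives (1.4).

(iii) follows from (i), (ii) and Proposition 5. ∎

## 4. Structure of a bound state

In this section and the next we assume, to get a contradiction, that $\lambda\notin\mathcal T$ is an eigenvalue. We take $\delta=0$, so that $\|u\|_1=\|\langle p\rangle^{1/2}u\|$. We fix a small $\varepsilon$, and then take $\kappa$ small compared with $\varepsilon$. Constants may depend on $\varepsilon$ and $\kappa$, but not on $\Lambda$.

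### 4.1. Representation on complex contours

The choices $\theta=\pm i\kappa$ and $e=\pm e_j$ give twelve contours $\Gamma_\theta$. We say that $u$ is *represented at scale $\Lambda$ with size $\Sigma$* if for each contour there is $U\in\mathcal X$ such that $L_\theta U=0$, $\|U\|_1\le\Sigma$, and

$$
\int f\,\hat u_n\,dp=\int(f\circ\Gamma_\theta)\,J_\theta^{1/2}\,U_n\,dp\tag{4.1}
$$

for all $n$ and all scalar Gaussians $f$.

**Lemma 7.** *Some nonzero $u\in\ker L$ is represented at scale $1$.*

*Proof.* Choose a finite Fourier sum $g$ with Gaussian coefficients whose projection $u$ onto $\ker L$ is nonzero. As $\zeta\to0$ along the imaginary axis, $-\zeta(L-\zeta)^{-1}g\to u$.

Expand $(L_\theta-\zeta)^{-1}g_\theta$ in a Laurent series. By (3.4), the coefficients of $\zeta^{-2},\zeta^{-3},\dots$ are orthogonal to $f_{\bar\theta}$ for all Gaussians $f$. They therefore vanish, because the kernels

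$$
(\mu/\pi)^{3/2}e^{-\mu(\Gamma_\theta(p)-\Gamma_\theta(p'))^2}J_\theta(p')
$$

form an approximate identity as $\mu\to\infty$. Let $-U$ be the residue. Then $L_\theta U=0$, and (3.4) gives (4.1). ∎

We keep this $u$ until the end of §5.

### 4.2. Decay in $n$ and analyticity in $x$

**Lemma 8.** *If $U\in\mathcal X$ and $L_{\pm i\kappa}U=0$, then*

$$
\|U_n\|_1\le(2\Lambda)^{C\Lambda}\Big(\frac C{\Lambda|n|}\Big)^{|n|/2d}\|U\|_1,
$$

*where the middle factor is $1$ for $n=0$.*

*Proof.* The mode $U_n$ satisfies the equation with $A$ deleted and right side $G_n=\sum_j\alpha\cdot A_jU_{n-j}$. By (3.3),

$$
\|U_n\|_1^2\le C\big(|\langle U_n,G_n\rangle|+\Lambda^{-1}\|G_n^-\|^2+\Lambda\|U_n^+\|^2\big).
$$

Pairing the equation with $U_n^+$ gives

$$
2|E_n|\,\|U_n^+\|^2\le C\|U_n\|_1^2+\|U_n^+\|\,\|G_n^+\|.
$$

Put $a_n^2=\|U_n\|_1^2+|n|\,\|U_n^+\|^2$ and $a_n'=\max_{|j|\le d}a_{n-j}$. The second inequality gives $\sup_na_n\le C\|U\|_1$. Since $\alpha\cdot A_j$ exchanges the ranges of $P_\pm$, for large $|n|$ we have

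$$
\|U_n^+\|\le|n|^{-1/2}a_n,\qquad\|U_n^-\|\le\Lambda^{-1/2}a_n,
$$

$$
\|G_n^+\|\le C\Lambda^{-1/2}a_n',\qquad\|G_n^-\|\le C|n|^{-1/2}a_n'.
$$

For $|n|\ge C\Lambda$ the term $\Lambda\|U_n^+\|^2$ can be absorbed, and we obtain

$$
a_n\le C(\Lambda|n|)^{-1/2}a_n'.
$$

Apply this repeatedly to $\sup_{|n'|\ge|n|}a_{n'}$, lowering $|n|$ by $d$ each time, and use Stirling's formula. The $O(\Lambda)$ missing steps with $|n|<C\Lambda$ cost a factor at most $(2\Lambda)^{C\Lambda}$. ∎

**Lemma 9.** *Suppose that (4.1) holds on the twelve contours, and let $\Sigma_n$ be the sum of the twelve norms $\|U_n\|_1$. There is $c>0$ with the following properties.*

*(i) $\hat u_n$ is analytic in every complex ball $|p-p_0|<c\langle p_0\rangle$, $p_0\in\mathbb R^3$. The supremum $u_n^*(p_0)$ of $|\hat u_n|$ over this ball satisfies*

$$
u_n^*(p_0)\le C\Sigma_n\langle p_0\rangle^{-2},\qquad\|u_n^*\|_1\le C\Sigma_n.
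$$

*(ii) $u_n$ is analytic in the cone $\mathcal C=\{|\operatorname{Im}x|<c|\operatorname{Re}x|\}$, and*

$$
|u_n(x)|\le C\Sigma_ne^{-c\Lambda|x|}\qquad(x\in\mathcal C,\ |\operatorname{Re}x|\ge1).
$$

The proof is in Appendix C.

### 4.3. Choice of scales

**Proposition 10.** *There is a sequence of pairs $(\Lambda,R)$, with $\Lambda\ge1$ and $R\to\infty$, along which*

$$
|u_n(x)|\le e^{C\Lambda R-c\Lambda|x|}\Big(\frac C{\Lambda|n|}\Big)^{|n|/2d}\qquad(x\in\mathcal C,\ |\operatorname{Re}x|\ge1),\tag{4.2}
$$

$$
\|u\|_{L^2(\{R\le|x|\le2R\}\times\mathbb T)}\ge e^{-C\Lambda R}.\tag{4.3}
$$

*Proof.* Let $\mu_j$ be the norm of $u$ on $\{j\le|x|\le j+1\}\times\mathbb T$. Lemmas 7–9 give (4.2) with $\Lambda=1$ for all $R\ge1$. If $e^{a|x|}u\notin\mathcal H$ for some $a$, then $\mu_R\ge e^{-(a+1)R}$ for infinitely many integers $R$, and we are done.

Suppose instead that $u$ decays faster than every exponential. Then $\hat u$ is entire. For any $\Lambda\ge1$, set

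$$
U=J_\theta^{1/2}\,\hat u\circ\Gamma_\theta,
$$

with $\Gamma_\theta$ taken at scale $\Lambda$.

For $|p|\ge\Lambda$ we have $|w(p)|\le2|p|$. So if $|\theta|$ is less than a constant independent of $\Lambda$, then $\Gamma_\theta(p)$ lies in the ball about $p$ given by Lemma 9(i) at scale $1$. For $|p|\le\Lambda$ we have $|\operatorname{Im}\Gamma_\theta(p)|\le\Lambda$. Therefore $U$ is an analytic $\mathcal H_1$-valued function of $\theta$, and

$$
\|U\|_1\le C\Lambda^2\|e^{2\Lambda|x|}u\|.
$$

Both (4.1) and the equation $L_\theta U=0$, read mode by mode, hold for real $\theta$. They persist for complex $\theta$ by analyticity. Thus, after decreasing $\kappa$ once, $u$ is represented at every scale $\Lambda$ with size $C\Lambda^2\|e^{2\Lambda|x|}u\|$.

Let $R=R(\Lambda)$ be an integer maximizing $e^{3\Lambda j}\mu_j$. Then

$$
\mu_R\ge c\,e^{-3\Lambda R},\qquad\|e^{2\Lambda|x|}u\|\le Ce^{2\Lambda+3\Lambda R}.
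$$

By Lemmas 8 and 9, it suffices to show that $R\ge\log\Lambda$ for arbitrarily large $\Lambda$.

If this fails, then $\mu_j\le Ce^{3\Lambda(\log\Lambda-j)}$ for all large $\Lambda$. The choice $\Lambda=e^{j-1}$ gives $\mu_j\le C\exp(-3e^{j-1})$. Consider

$$
z\mapsto u(z\,\cdot\,,\cdot)\in L^2(\{1<|x|<2\}\times\mathbb T).
$$

This function is analytic and bounded in a sector $|z|>2$, $|\arg z|<c$. On the real axis it decays faster than $e^{-z^a}$ for every $a$. By the Phragmén–Lindelöf principle it vanishes. Analyticity then gives $u=0$, a contradiction. ∎

## 5. Absence of bound states away from the thresholds

We show that (4.2) and (4.3) are incompatible. All limits are taken along the sequence of Proposition 10. Put

$$
h=(\Lambda R)^{-1}\to0,\qquad Z=(\Lambda^2R)^{1/2d}\to\infty.
$$

A quantity is *negligible* if it is $O(e^{-B/h})$ for every $B$.

### 5.1. The rescaled equation

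Write $L=\mathcal D-(N-V)$, where $\mathcal D=\alpha\cdot(p-A-Ne_3)+\beta m$. Applying $\mathcal D+(N-V)$ to $Lu=0$ gives, for $x\ne0$,

$$
\Big[(p-A)^2+m^2-2N(p_3-V)-V^2-i\alpha\cdot\nabla V-2i(\alpha\cdot A')P_+\Big]u=0.\tag{5.1}
$$

Define

$$
y=\frac xR,\qquad\tau_n=\frac{hn}{2d},\qquad F(y,\tau_n)=Z^n\big(u_n^++R^{-1/2}u_n^-\big)(Ry).
$$

Let $D=-ih\nabla_y=p/\Lambda$. Let $S_jF(\cdot,\tau_n)=F(\cdot,\tau_{n-j})$, and let $S=S_{2d}$, which is the shift of $\tau$ by $h$. Multiplying the $n$-th mode of (5.1) by $-Z^{n-2d}/(4d\omega)$, we get

$$
(\tau D_3-bS+E+hG)F=0,\qquad b=\frac{A_d\cdot A_d}{4d\omega}\ne0.\tag{5.2}
$$

Here $E$ is a finite sum of operators $D^\nu S_j$, $|\nu|\le2$, with *scalar* constant coefficients tending to zero. The operator $G$ is a finite sum of shifts with matrix coefficients that are $O(1+|\tau|)$ for $|y|\ge1/2$.

To check this, we list the terms of (5.1) after multiplication by $Z^{n-2d}$.

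- $-2Np_3$ gives $-(4d\omega\tau+2h\lambda)D_3$.
- The $j$-th harmonic of $A^2$ acquires the factor $Z^{j-2d}$, so only $j=2d$ survives in the limit.
- $p^2$ gives $R^{-1}D^2$, and the coefficients from $A\cdot p$ are $O(\Lambda Z^{-d})=O(R^{-1/2})$.
- $2NV$ gives $O(h(1+|\tau|))$. The terms $m^2$, $V^2$ and $\alpha\cdot\nabla V$ give $O(h)$.
- The last term maps $u^+$ into the range of $P_-$. Its coefficients are therefore $O(R^{-1/2}Z^{-d})=O(h)$.

By (4.2), for $y\in\mathcal C$ with $|\operatorname{Re}y|\ge1/4$,

$$
|F(y,\tau_n)|\le\begin{cases}\exp\big[h^{-1}\big(C_0(1+\tau_n)-c|y_3|-\tau_n\log\tau_n\big)\big],&n\ge0,\\[2pt] Z^{-|n|}e^{C_0/h},&n<0.\end{cases}\tag{5.3}
$$

For a set $O$ of points $(y,\tau)$, we denote by $\|\cdot\|_O$ the norm on $O$ that is $L^2$ in $y$ and $\ell^2$ in $n$.

**Lemma 11.** *Let $O\subset\{|y|\ge1/2\}\times\mathbb R$ be a bounded open set, or the product of a ball with $\mathbb R$. Let $\Phi$ be real on $O$, with a bounded extension, analytic in $y$, to a fixed complex neighborhood. Put $W=e^{\Phi/h}F$ and suppose that $\|W\|_O\ge e^{-B/h}$ for some $B$. If $O'\subset O$ is at positive distance from $\partial O$, then*

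$$
\|D^\nu W\|_{O'}\le C_\nu\|W\|_O.
$$

*Proof.* The function $z\mapsto W(\cdot+z,\cdot)\in L^2(O')$ is analytic in a fixed polydisk. By (5.3) and the lower bound, its norm there is at most $e^{C/h}\|W\|_O$. For real $z$ its norm is at most $\|W\|_O$.

The two-constants theorem, applied in each variable, gives the bound $e^{C|\operatorname{Im}z|/h}\|W\|_O$ in a smaller polydisk. Now use Cauchy's formula on the circles $|z_j|=h$. ∎

### 5.2. The high modes

Let $y^0=(1,0,0)$ and $\mathcal B=\{|y-y^0|<1/8\}$.

**Proposition 12.** *For every $\tau_0>0$, the norm of $(1+\tau^2)F$ on $\mathcal B\times\{|\tau|\ge\tau_0\}$ is negligible.*

*Proof.* By (5.3), the part with $\tau\le-\tau_0$ is negligible. The part with $\tau\ge\tau_1$ is $O(e^{-B/h})$ once $\tau_1$ is large in terms of $B$. It therefore suffices to treat a compact interval $[\tau_0,\tau_1]\subset(0,\infty)$.

*Step 1: the weight.* Fix

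$$
\eta=\min\{c,\ 1/3,\ |b|e^{-C_0-2}/4\}.
$$

Let $\mu\ge1$ be arbitrary, and let $0<\eta_1\le\eta$ be chosen below. Put

$$
s=\big(y_3^2+(\tau+1)^2\big)^{1/2},\qquad\Psi=\eta s+\tau(\mu-\eta_1\log s),\qquad a=be^{\Psi_\tau}.
$$

Subscripts $3$ and $\tau$ on weights denote derivatives. Define $s_1$ by $\mu-\eta_1\log s_1=-C_0-1$, and set

$$
O=\{|y_\perp-y^0_\perp|<\tfrac12,\ \tau>\mu^{-1},\ s<3s_1\},
$$

$$
O_0=\{|y_\perp-y^0_\perp|<\tfrac14,\ \tau>2\mu^{-1},\ s<s_1\}.
$$

On $O$ we have $-C_0-2\le\Psi_\tau\le\mu+1$ and $|\Psi_3|\le2\eta\le|a|/2$. So the matrix

$$
\begin{pmatrix}1&-\Psi_3\\-\Psi_3&|a|^2\end{pmatrix}
$$

is positive definite, with upper and lower bounds independent of $\eta_1$.

In the variables $(y_3,\tau)$, the Hessian of $s$ is nonnegative with trace $1/s$, and that of $\tau\log s$ is $O(1/s)$. Choosing $\eta_1$ small in terms of $\mu$, we therefore obtain

$$
Q:=\Psi_{33}-2\Psi_3\Psi_{3\tau}+|a|^2\Psi_{\tau\tau}\ge c_\mu>0\quad\text{on }O.\tag{5.4}
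$$

Now take

$$
\Phi=\Psi+\tau\log\tau-\tau-(8|y_\perp-y_\perp^0|)^{2l},\qquad W=e^{\Phi/h}F,
$$

where $l$ is a large integer. Since $\eta s\le c|y_3|+\tau+1$, (5.3) gives

$$
h\log|W|\le C_0+1+\tau(C_0+\mu-\eta_1\log s)-(8|y_\perp-y_\perp^0|)^{2l}.
$$

On $O$ the right side is at most $3C_0+3$ if $s\ge s_1$ or $\tau\le2/\mu$. For large $l$ the same holds if $|y_\perp-y_\perp^0|\ge1/4$. Hence, for small $h$,

$$
\|W\|_{O\setminus O_0}\le e^{C_1/h},\qquad C_1=3C_0+4.\tag{5.5}
$$

The constant $C_1$ does not depend on $\mu$.

*Step 2: the commutator.* We claim that $\|W\|_{O_0}\le e^{C_1/h}$ for small $h$. Otherwise, along a subsequence,

$$
1\le\|W\|_O\le2\|W\|_{O_0}.
$$

Choose $\chi\in C_c^\infty(O)$ equal to $1$ on $O_0$, and put $f=\chi W/\|\chi W\|$. By Lemma 11, $\|D^\nu f\|=O(1)$ for each $\nu$.

Divide (5.2) by $\tau$, conjugate by $e^{\Phi/h}$, and commute with $\chi$. Using Lemma 11 again, we find

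$$
\|(T+E')f\|=O(h),\qquad T=X-Y,\qquad X=D_3+i\Psi_3,\qquad Y=aS.\tag{5.6}
$$

Here $E'$ is a finite sum of operators $D^\nu S_j$ with scalar coefficients tending to zero in $C^\infty$ near $\operatorname{supp}\chi$. In particular $\|Xf-Yf\|\to0$.

The commutator of two operators of the form (smooth scalar function)$\,\cdot D^\nu S_j$ is $h$ times a sum of operators of the same form. Hence

$$
\|(T+E')f\|^2\ge\langle f,[(T+E')^*,T+E']f\rangle=\langle f,[T^*,T]f\rangle+o(h).
$$

Up to terms $O(h^2)$,

$$
[X^*,X]=2h\Psi_{33},\qquad[Y^*,Y]=2h|a|^2\Psi_{\tau\tau},
$$

$$
[X^*,Y]=-2ih\Psi_{3\tau}Y,\qquad[Y^*,X]=[X^*,Y]^*.
$$

Also, since $\|Xf-Yf\|\to0$,

$$
\operatorname{Im}\langle f,\Psi_{3\tau}Yf\rangle=\operatorname{Im}\langle f,\Psi_{3\tau}Xf\rangle+o(1)=\langle f,\Psi_{3\tau}\Psi_3f\rangle+o(1).
$$

Combining these relations with (5.4),

$$
\|(T+E')f\|^2\ge2h\langle f,Qf\rangle+o(h)\ge2c_\mu h+o(h).
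$$

This contradicts (5.6), and the claim follows.

*Step 3: conclusion.* For large $\mu$, the set $\mathcal B\times[\tau_0,\tau_1]$ lies in $O_0$. On it $\Phi\ge\tau_0\mu-C$, with $C$ independent of $\mu$. So the norm of $F$ on this set is at most $e^{(C_1+C-\tau_0\mu)/h}$ for small $h$. Since $\mu$ is arbitrary, it is negligible. ∎

### 5.3. The remaining modes

**Lemma 13.** *Let $\mathcal B'=\{|y-y^0|<1/32\}$. Then $\|F\|_{\mathcal B'\times\mathbb R}$ is negligible.*

*Proof.* Suppose that this norm is at least $e^{-B/h}$ along a subsequence. Take

$$
\Phi=-(32|y-y^0|)^{2l},\qquad W=e^{\Phi/h}F.
$$

Choose $\chi\in C_c^\infty(\mathcal B)$ equal to $1$ for $|y-y^0|\le1/16$. By (5.3), if $l$ is large,

$$
e^{-(B+1)/h}\le\|W\|_{\mathcal B\times\mathbb R}\le2\|\chi W\|.
$$

Put $f=\chi W/\|\chi W\|$. Lemma 11 gives $\|D^\nu f\|=O(1)$. Proposition 12, in which $\tau_0$ is arbitrary, shows that the norms of $\tau W$ and $\tau^2W$ on $\mathcal B\times\mathbb R$ are $o(\|\chi W\|)$. Consequently $\|\tau f\|\to0$ and

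$$
\|\tau D_3f\|^2\le\|\tau^2f\|\,\|D_3^2f\|\to0.
$$

Equation (5.2) now gives

$$
bSf=\tau(D_3+i\Phi_3)f+o(1)=o(1).
$$

This is impossible, because $b\ne0$ and $\|Sf\|=1$. ∎

*Proof of Proposition 4.* By Lemma 13, $\sum_{n\ge0}\|u_n(R\,\cdot)\|^2_{L^2(\mathcal B')}$ is negligible. The same argument with $n$ replaced by $-n$ treats the negative modes; it uses $A_{-d}\cdot A_{-d}\neq0$. Thus $u(Ry,\varphi)$ is negligible in $L^2(\mathcal B'\times\mathbb T)$.

By (4.2), $y\mapsto u(Ry,\cdot)$ is analytic and bounded by $e^{C/h}$ on the connected set $\mathcal C\cap\{|\operatorname{Re}y|>1/4\}$. The two-constants theorem, applied along chains of balls, shows that it is negligible on every compact subset. This contradicts (4.3). ∎

## 6. The thresholds

In this section $\lambda$ is arbitrary. Let

$$
\mathcal Q=\{u\in\mathcal H:\ |p|^{1/2}u\in\mathcal H,\ |N|^{1/2}u^+\in\mathcal H\}.
$$

The operator $L$ defines a bounded Hermitian form on $\mathcal Q$.

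**Lemma 14.** $\ker L\subset\mathcal Q$.

*Proof.* Let $Lu=0$, and take $\Lambda=1$, $\delta>0$. For small real $\theta$ we have $(L+B_\theta)u_\theta=0$, with $B_\theta$ bounded. Hence $\langle u,B_\theta u_\theta\rangle=0$. Dividing by $\theta$ and letting $\theta\to0$ shows that the left side of (3.2) vanishes at $\theta=0$.

Therefore $\|u\|_1\le C\|u\|$ uniformly in $\delta$. Letting $\delta\to0$ gives $|p|^{1/2}u\in\mathcal H$. Pairing the $n$-th mode of $Lu=0$ with $u_n^+$ then gives $\sum_n|E_n|\,\|u_n^+\|^2<\infty$. ∎

The next proposition says that the mean energy of a bound state, measured on the surfaces $\varphi=\text{const}$, lies strictly between $-M$ and $M$. Recall that $M=1$.

**Proposition 15.** *If $0\ne u\in\ker L$, then $|\langle u^+,Nu^+\rangle|<\|u^+\|^2$.*

*Proof.* Put $\Pi=\beta m-\alpha\cdot A(\varphi)$, so that $\Pi^2=m^2+A^2$. We derive three virial identities in $\mathcal Q$, using finite transformations as in [17].

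First, the translate $u^a(p)=u(p+ae_3)$ solves $(L+a\alpha_3)u^a=0$. So $\langle u,\alpha_3u^a\rangle=0$ for $a\ne0$. Letting $a\to0$,

$$
\|u^+\|=\|u^-\|.\tag{6.1}
$$

Second, the dilate $u^a(p)=u(ap)$ solves $[a(\alpha\cdot p+V)+\Pi-2NP_+]u^a=0$. Comparing with $Lu=0$ gives $\langle u,(\Pi-2NP_+)u^a\rangle=0$ for $a\ne1$. Letting $a\to1$,

$$
\langle u^+,Nu^+\rangle=\operatorname{Re}\langle u^-,\Pi u^+\rangle.\tag{6.2}
$$

Third, for a real trigonometric polynomial $f(\varphi)$,

$$
0=\langle u,[L,f]u\rangle=-2i\langle u^+,f'u^+\rangle.
$$

The function $m^2+A^2-1$ has mean zero, so we may take it as $f'$. This gives

$$
\|\Pi u^+\|=\|u^+\|.\tag{6.3}
$$

By (6.1)–(6.3), $|\langle u^+,Nu^+\rangle|\le\|u^+\|^2$. Equality forces $u^-=\sigma\Pi u^+$ with $\sigma=\pm1$.

Suppose that this holds. The equation $(Lu)^-=0$ then shows that, for almost every $\varphi$, the function $g=e^{-i\sigma x_3}u^+(\cdot,\varphi)\in L^2(\mathbb R^3)$ satisfies

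$$
\Big(\Pi p_3-\sigma\,\alpha_\perp\cdot p_\perp+\frac{\gamma\,\Pi}{|x|}\Big)g=0\qquad(x\ne0).
$$

This system is invariant under dilations. It is also elliptic, since the square of its principal symbol is $m^2p_3^2+|Ap_3+\sigma p_\perp|^2$.

Take the Fourier transform of $|x|^{3/2}g$ in $\log|x|$. For almost every real $\xi$, the result lies in the kernel of an operator $\mathcal A_0+\xi\mathcal A_1$ on $S^2$. This family is elliptic with parameter, hence invertible for large real $\xi$. By the analytic Fredholm theorem it is invertible outside a discrete set. So $g=0$, whence $u^+=0$, and $u=0$ by (6.1). This is a contradiction. ∎

*Proof of Proposition 5.* The point spectrum of $K$ is invariant under translation by $\omega$, so it suffices to consider $\lambda=\pm1$. Fix one sign.

Identify $u$ with its sequence of modes $(u_n)$. Then $\mathcal Q$ is a separable Hilbert space independent of $\omega$, and

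$$
L=L'-2\omega\,\mathfrak n,\qquad\mathfrak n(u,u')=\sum_nn\,\langle u_n^+,u_n'^{\,+}\rangle,
$$

where the form $L'$ does not depend on $\omega$. The form $\mathfrak n$ is continuous on $\mathcal Q$.

For each $\omega$ at which $\lambda$ is an eigenvalue, choose an eigenfunction $u^\omega$. Subtracting the equations gives

$$
\mathfrak n(u^\omega,u^{\omega'})=0\qquad(\omega\ne\omega').
$$

On the other hand, Proposition 15 gives, for $u=u^\omega$,

$$
\omega\,\mathfrak n(u,u)=\langle u^+,Nu^+\rangle-\lambda\|u^+\|^2\ne0.
$$

So no $u^\omega$ is a limit of the others. By separability, there are at most countably many of them. ∎

## 7. Appendixes

### A. Proof of Lemma 2

Put $\varpi=\rho/\langle p\rangle=(1+\delta\langle p\rangle)^{-1}$. A prime on $\varpi$ means evaluation at $p'$.

*Bounds on the Coulomb kernel.* The Hardy and Kato inequalities are

$$
|x|^{-2}\le4p^2,\qquad|x|^{-1}\le\tfrac\pi2|p|
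$$

(see [11, §V.5]). They show that $\langle p\rangle^{-1}k$ has norm at most $2$ on $L^2$, and also for the norm $\|\langle p\rangle^{1/2}\cdot\|$. For $\delta>0$,

$$
\|u\|_1^2=\inf_{u=u'+u''}\big(\|\langle p\rangle^{1/2}u'\|^2+\delta^{-1}\|u''\|^2\big).
$$

Hence, for all $\delta\in[0,1]$,

$$
\|ku\|_*\le2\|u\|_1,\qquad\iint(\varpi+\varpi')\,k\,|u(p)|\,|\tilde u(p')|\,dp\,dp'\le4\|u\|_1\|\tilde u\|_1.\tag{7.1}
$$

*Bounds on the vector field.* Let $\Omega=(p,\Lambda)/\langle p\rangle\in S^3$. The vector $v_0=v/\rho$ consists of the first three components of the unit vector $2\Omega_3\Omega-e_3$. Therefore $|v_0|\le1$ and

$$
|v_0(p)-v_0(p')|\le2|\Omega(p)-\Omega(p')|\le\frac{2|p-p'|}{(\langle p\rangle\langle p'\rangle)^{1/2}}.
$$

Also $|\rho(p)-\rho(p')|\le\varpi\varpi'|p-p'|$. Assuming without loss of generality that $\rho(p)\le\rho(p')$, we get

$$
|w(p)-w(p')|\le(3+\varepsilon)(\varpi\varpi')^{1/2}|p-p'|.
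$$

Now differentiate the kernel of $V_\theta$ logarithmically in $\theta$. Up to a factor $1+O(\varepsilon+|\theta|)$, the two Jacobians contribute at most $\frac92(\varpi+\varpi')$ and the denominator at most $3(\varpi+\varpi')$. By (7.1),

$$
\|\partial_\theta V_\theta\|_{\mathcal H_1\to\mathcal H_{-1}}\le30\gamma+C(\varepsilon+|\theta|)\le\tfrac34+C(\varepsilon+|\theta|).\tag{7.2}
$$

This proves the assertions about $B_\theta$.

*Positivity.* Let $D_\Lambda=\alpha\cdot p+\beta\Lambda$. The anticommutation relations give

$$
D_\Lambda\alpha_3D_\Lambda=2qD_\Lambda-\langle p\rangle^2\alpha_3.
$$

Substituting $\alpha_3=1-2P_-$ on the left, we obtain

$$
\alpha\cdot\big(2qp-\langle p\rangle^2e_3\big)=\langle p\rangle^2-2D_\Lambda P_-D_\Lambda-2q\Lambda\beta.
$$

Since $\beta$ exchanges the ranges of $P_\pm$, it follows that

$$
\langle u,\alpha\cdot v\,u\rangle\ge\|u\|_1^2-2\|(D_\Lambda u)^-\|_*^2-4\Lambda\|u^+\|_*\|u\|_1.\tag{7.3}
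$$

The minus component of (2.2) does not contain $N$:

$$
(D_\Lambda u)^-=(Lu)^--Vu^-+\big((\Lambda-m)\beta+\alpha\cdot A\big)u^+.
$$

By (7.1),

$$
2\|(D_\Lambda u)^-\|_*^2\le16\gamma^2\|u\|_1^2+C\|(Lu)^-\|_*^2+C\Lambda^2\|u^+\|_*^2.
$$

We have $\partial_\theta B_\theta=\alpha\cdot w+\partial_\theta V_\theta$ and $1-\frac34-16\gamma^2\ge0.24$. So (7.2) and (7.3) give (3.2).

The operator $B_{\operatorname{Re}\theta}$ is symmetric. Integrate (3.2) along the vertical segment from $\operatorname{Re}\theta$ to $\theta$, and use

$$
\|(Lu)^-\|_*\le\|(L_\theta u)^-\|_*+C|\theta|\,\|u\|_1.
$$

This gives (3.3). The proof for a single mode with $A$ deleted is identical. ∎

### B. Proof of Proposition 3

We treat $\operatorname{Im}\theta=\kappa>0$; the other sign is symmetric. Let $0\le y\le1$, $u\in\mathcal X$ and $g=(L_\theta+iy)u$. By (3.3), for small $\theta$,

$$
\frac\kappa6\|u\|_1^2+\frac y2\|u\|^2\le|\langle u,g\rangle|+C\kappa\big(\|g\|_{-1}^2+\|u^+\|_*^2\big).\tag{7.4}
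$$

*Invertibility for $y\ge C_2\kappa$.* If $C_2$ is large, the last term is at most $\frac y4\|u\|^2$. So $L_\theta+iy:\mathcal X\to\mathcal H_{-1}$ is injective with closed range. A vector in $\mathcal H_1$ annihilating the range solves $(L_{\bar\theta}-iy)u=0$. It therefore lies in $\mathcal X$, and vanishes by the same estimate. Thus $L_\theta+iy$ is invertible.

*The free operator for $\theta=i\kappa$ and $y\le C_2\kappa$.* We check (2.3) at the points $\Gamma_\theta(p)$, with $\zeta=-iy$.

The first quantity is $q+i(\kappa w_3-y)$. It is nonzero because $w_3<0$ when $q=0$.

Put $f_n=\langle p\rangle^2-2E_nq$. The second quantity has real and imaginary parts

$$
f_n-\kappa^2w^2+y^2\qquad\text{and}\qquad2\kappa(p-E_ne_3)\cdot w+2E_ny.
$$

Suppose that the real part vanishes. Then $2E_nq=\langle p\rangle^2(1+O(\kappa^2))$. Since $2|q|\le\langle p\rangle^2$, this gives $|E_n|\ge1-O(\kappa^2)$. Since $|q|\le\langle p\rangle$, it also gives $\langle p\rangle\le3|E_n|$. As $\lambda\notin\mathcal T$, for small $\kappa$ we must have $|E_n|\ge1+c$, with $c>0$ independent of $n$.

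The identity

$$
(p-E_ne_3)\cdot\big(2qp-\langle p\rangle^2e_3\big)=E_n\langle p\rangle^2-2q+qf_n
$$

now yields

$$
(p-E_ne_3)\cdot w=E_n\rho\,\big(1-E_n^{-2}+O(\kappa^2+\varepsilon)\big).
$$

For small $\varepsilon$ and $\kappa$, the imaginary part therefore has the sign of $E_n$ and is nonzero. By Remark 1, $R^0(p)=(L^0(\Gamma_\theta(p))+iy)^{-1}$ exists on $L^2(\mathbb T;\mathbb C^4)$. It is norm continuous in $p$.

*Compactness.* Let $\chi_r$ be the projection onto $|p|\le r$, $|E_n|\le r$. The plus component of the equation and (7.1) give $\|Nu^+\|_*\le C(\|u\|_1+\|g\|_{-1})$. Hence

$$
\|u^+\|_*\le\sqrt2\,\|\chi_ru\|+Cr^{-1}\big(\|u\|_1+\|g\|_{-1}\big).
$$

Moreover, $\chi_ru=\chi_rR^0(g-V_\theta u)$.

The operator $\chi_rR^0V_\theta$ is compact on $\mathcal H$. Indeed, $\mathbf 1_{|p|\le r}V_\theta$ is compact on $L^2(\mathbb R^3)$, since its kernel is $O(|p-p'|^{-2})$. Also, $\chi_rR^0(p)$ is a continuous finite-rank function on a compact set of $p$, so it is uniformly approximable by operators acting on finitely many Fourier modes.

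Taking $r$ large in (7.4), we obtain

$$
\|u\|_{\mathcal X}\le C_\kappa\big(\|g\|_{-1}+\|\chi_rR^0V_\theta u\|\big).
$$

Thus $L_\theta+iy$ is semi-Fredholm for all $y\in[0,1]$, and invertible at $y=1$. By stability of the index [11, §IV.5], $L_\theta-\zeta$ is Fredholm of index zero in a convex neighborhood of $[-i,0]$. By the analytic Fredholm theorem its inverse is meromorphic there.

*Identification.* Fix $y\in[\frac12,1]$ and admissible $f,g$. The function

$$
\theta\mapsto\langle f_{\bar\theta},(L_\theta+iy)^{-1}g_\theta\rangle
$$

is analytic in a small upper half-disk. By (7.4), the vectors $(L_\theta+iy)^{-1}g_\theta$ are bounded in $\mathcal H$.

Let $\theta$ tend to a real point $a$. Testing against the core shows that every weak limit $u$ solves $(L_a+iy)u=g_a$. By unitary equivalence, $u=((L+iy)^{-1}g)_a$. So our function has the constant boundary value $\langle f,(L+iy)^{-1}g\rangle$ on a real interval, and is therefore constant. This is (3.4) for $\zeta\in[-i,-i/2]$. The general case follows by analytic continuation in $\zeta$. ∎

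### C. Proof of Lemma 9

(i) The statement is invariant under scaling of $p$, so we may take $\Lambda=1$. We use the Fourier–Bros–Iagolnitzer inversion formula (cf. [9, §9.6]). For $g\in L^2(\mathbb R^3)$ and $\ell>0$,

$$
g(p)=\frac1{(2\pi)^3}\int dy\int e^{iy\cdot(p-p')-|y|(p-p')^2/\ell}\Big(1+\frac{iy\cdot(p-p')}{\ell|y|}\Big)g(p')\,dp',\tag{7.5}
$$

where the outer integral converges in $L^2$.

To verify (7.5), note that the inner integral, including the prefactor, is a Fourier multiplier. Its symbol is $(\ell/4\pi)^{3/2}e^{-\ell\xi^2/4}\det(\partial\xi/\partial y)$, where $\xi=(y-x)/|y|^{1/2}$. For $x\neq0$, the map $y\mapsto\xi$ has degree one and multiplicity at most four. So the symbol has $y$-integral $1$, and its modulus has $y$-integral at most $4$.

Take $g=\hat u_n$, $\ell=\langle p_0\rangle$, and $p$ complex with $|p-p_0|<c\ell$. Given $y$, choose $\sigma=\pm1$ and $e$ so that

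$$
\sigma\,y\cdot v(p_0)\le0,\qquad\sigma\,y\cdot e\le-|y|/2.
$$

By (4.1), we may evaluate the inner integral on the contour with $\theta=i\sigma\kappa$. Put $r=|p'-p_0|/\ell$. Since $w$ is Lipschitz and $|w(p_0)|\le2\ell$, the real part of the exponent is at most

$$
|y|\ell\Big(c-\frac{\kappa\varepsilon}2+C\kappa r-\frac{r^2}3+C(c^2+\kappa^2)\Big)\le-\frac{|y|\ell}4(\kappa\varepsilon+r^2),
$$

provided that $\kappa\ll\varepsilon$ and $c\ll\kappa\varepsilon$.

The $y$-integral therefore converges absolutely and defines an analytic function of $p$. It satisfies

$$
u_n^*(p_0)\le C\ell^{-3}\sum_{\rm contours}\int\Big(1+\frac{|p'|}\ell\Big)^{-5}|U_n(p')|\,dp'.
$$

The Cauchy–Schwarz inequality gives $u_n^*(p_0)\le C\Sigma_n\ell^{-2}$.

For the second bound, consider the dyadic shells $\langle p_0\rangle\sim\ell$ and $\langle p'\rangle\sim\ell'$. Between these shells the integral operator above has $\mathcal H_1$-norm at most $C(\ell'/\ell)(1+\ell'/\ell)^{-5}$. Schur's test gives $\|u_n^*\|_1\le C\Sigma_n$.

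(ii) Return to general $\Lambda$, and let $x$ be near a real ray with unit direction $\hat x$. In the inverse Fourier integral, shift the contour to $p+\frac i2c\langle p\rangle\hat x$. The shift is justified by inserting a Gaussian factor and then removing it.

On the new contour, for $x$ in a narrow complex cone about the ray,

$$
|e^{ip\cdot x}|\le e^{-c\langle p\rangle|\operatorname{Re}x|/4}.
$$

Together with (i), this gives analyticity in $x$. For $|\operatorname{Re}x|\ge1$ it also gives

$$
|u_n(x)|\le C\Sigma_n\,e^{-c\Lambda|\operatorname{Re}x|/8}\int|p|^{-2}e^{-c|p|/8}dp.
$$

Decreasing $c$ completes the proof. ∎
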